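\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Def}{\mathrm{Def}_{\mathrm{Mor}}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Lt}{\otimes^{L}}
\newcommand{\hot}{\mathbin{\hat{\otimes}}}
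\newcommand{\hB}{\hat{B}}

\title{On Morita deformations of smooth and proper dg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maurer--Cartan elements in the Hochschild complex of a dg algebra describe curved deformations. The curvature problem asks whether these can be replaced by ordinary dg deformations of a Morita equivalent algebra. We prove that in characteristic zero the answer is positive for every smooth and proper dg algebra, over every Artin local base, with no assumption on obstructions. It follows that the Hochschild complex controls the Morita deformations of such an algebra. The result holds for a larger class of dg algebras, defined by a bound on derived tensor products. The uncurved compact generator is obtained from twisted complexes over Ore extensions, by comparing two filtrations of one module over a ring of pseudo-differential operators.
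\end{abstract}

\maketitle

\section{Introduction}

In non-commutative algebraic geometry a space is presented by a dg algebra or a dg category, and Morita equivalent presentations describe the same space. The place of smooth projective varieties is taken by the smooth and proper dg algebras. Besides the derived categories of such varieties, they model all semiorthogonal components of these categories, and many categories arising in representation theory and mirror symmetry. A basic expectation is that the Hochschild complex controls the deformations of these spaces, just as it controls the deformations of an ordinary algebra.

Let $A$ be a dg algebra over a field $k$ of characteristic zero, and let $R$ be an Artin local $k$-algebra with residue field $k$. A Morita deformation of $A$ is a flat dg $R$-algebra whose reduction comes with a Morita equivalence to $A$. It determines a gauge class of Maurer--Cartan elements in the Hochschild complex of $A$, so there is a map
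\begin{equation}\label{theta}
\Theta: \Def(A;R) \lra \MC(A;R).
\end{equation}
The expectation is that $\Theta$ is a bijection. The difficulty is that a Maurer--Cartan element describes a \emph{curved} deformation, over which the free module of rank one no longer exists. De Deken and Lowen \cite{DL} proposed to compensate the curvature by attaching connections to twisted objects and keeping those objects which become uncurved. They also pointed out the danger in this procedure, namely that too few objects may survive. For the graded field $k[u,u^{-1}]$ with $u$ of degree two, all the surviving objects are contractible, and $\Theta$ is not surjective \cite{KL}. In general, a Maurer--Cartan element lies in the image of $\Theta$ when some \emph{compact generator} survives.

When the cohomology of $A$ is bounded above, much is known. For $R = k[\epsilon]$, Keller and Lowen \cite{KL} showed that the image of $\Theta$ generates $\HH^2(A)$. A description of the image which would give surjectivity had been announced in \cite{Ke2}, but this is not obtained in \cite{KL}. Lowen and Van den Bergh \cite{LV2} proved that $\Theta$ is injective for $R = k[t]/(t^{n+1})$, and that its image contains the elements which extend to $k[t]/(t^{n+2})$. They also solved the problem over $k[[t]]$, as did Blanc, Katzarkov and Pandit \cite{BKP}. These constructions need the deformation to extend to a higher order. Lurie \cite[\S 5.3]{Lu} treats all Artin bases, but for surjectivity he assumes generators without self-extensions in degrees $\geq 2$. For schemes one can work with affine covers \cite{To, LV1}. In this direction, Kurama \cite{Ku} recently showed that the compactly generated deformations of a smooth proper variety $X$ with $H^0(X, \wedge^2 T_X) = 0$ form a deformation functor. A different line of work modifies the notion of deformation, by allowing curved algebras \cite{Le} or categorical square zero extensions \cite{LL}, or by including a t-structure in the data \cite{GLSV, Iw}. To our knowledge, the surjectivity of \eqref{theta} for smooth and proper $A$ has remained open, even for $R = k[\epsilon]$.

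In this paper we prove that \emph{the map \eqref{theta} is a bijection for every smooth and proper dg algebra $A$ and every $R$} (Theorem \ref{thmbij} and Corollary \ref{corsmooth}). In particular, every class in $\HH^2(A)$ comes from a first order Morita deformation, whether or not it is obstructed, and the Morita deformations of $A$ form a deformation functor with a hull. All we use about $A$ is that it is \emph{Tor-bounded}: its cohomology is bounded above, and derived tensor products over $A$ raise cohomological degrees by a bounded amount (\S \ref{partor}). Every smooth dg algebra with bounded above cohomology has this property.

The main point is the construction of an uncurved compact generator (Theorem \ref{thmmain}). After the preliminaries of \S \ref{parcurved}, it is carried out in two steps:
\begin{enumerate}
\item[(a)] over an Ore extension $B = \Gamma[\partial]$ of a Tor-bounded dg algebra $\Gamma$, with $\partial$ of positive even degree, we construct a twisted complex which is a compact generator over $\Gamma$ (\S \ref{parore});
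\item[(b)] we resolve $k$ over $R$ by adjoining variables, remove the curvature over this resolution, and then discard the variables one at a time (\S \ref{parremove}).
\end{enumerate}
In (b), an odd variable is discarded by restriction of scalars, which is the mechanism behind the two-sided cone of \cite{LV2}. For an even variable $y$, restriction of scalars gives a module of infinite rank. Step (a), with $\partial = \partial/\partial y$, brings it back to finite rank.

The new idea lies in (a). A twisted complex over $B$ is compact over $\Gamma$ as soon as it becomes zero over the ring $\hB$ of pseudo-differential operators. The symbols $\partial^s$ place the shifts of $\hB$ by multiples of $\deg \partial$ in a single algebraic family over the $s$-line. Using this family and the cohomology of line bundles on $\mathbb{P}^1$, we construct one $\hB$-module which lifts to twisted complexes over $B$ with generators in arbitrarily high degrees (\S \ref{parexchange}). Morphisms of high degree always lift from $\hB$ to $B$. So two such lifts which lie far apart are related by a morphism, and its cone becomes zero over $\hB$.

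Several ingredients are borrowed. The passage from $X$ to $X \oplus X[1]$ is Thomason's \cite{TT}, and the use of $\mathbb{P}^1$ follows Beilinson \cite{Be}. The resolution in (b) is due to Tate and Gulliksen \cite{Ta, Gu}. Tor-boundedness is close in spirit to Neeman's approximability \cite{Ne}, and the injectivity of $\Theta$ is proved by the method of \cite{KL}. We work with ordinary Artin rings throughout, and make no claim about dg Artin bases. The Appendix \S \ref{parappendix} collects the forms of Nakayama's lemma that we need.

\section{Curved deformations}\label{parcurved}

Throughout, $k$ is a field of characteristic zero and $(R, \mm)$ is a commutative Artin local $k$-algebra with residue field $k$. In this section we introduce Tor-bounded dg algebras, and we relate curved deformations to Morita deformations.

\subsection{Twisted complexes}\label{partw}
Gradings are cohomological, and modules are right modules unless stated otherwise. For a complex $X$ we put
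$$\sup X = \sup \{ n \mid H^n(X) \neq 0 \},$$
and we call $X$ \emph{bounded above} if $\sup X < \infty$. A graded $R$-module $X$ is \emph{$R$-free} if its components are free, and its \emph{reduction} is $\bar{X} = X/\mm X$.

A \emph{twisted complex} over a dg algebra $B$ is a dg module with a finite filtration by dg submodules whose subquotients are of the form $B[-n]$. These subquotients are its \emph{cells}, and $n$ is the \emph{degree} of the cell $B[-n]$. The compact objects of the derived category $D(B)$ are the direct summands of twisted complexes. A \emph{compact generator} is an object which generates them as a thick subcategory. We use the following standard facts.
\begin{enumerate}
\item If $X$ is compact, then $X \oplus X[1]$ is isomorphic in $D(B)$ to a twisted complex, namely to the cone of an idempotent.
\item Every dg module is a filtered homotopy colimit of twisted complexes.
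\item If $H$ is semi-free with generators in degrees $\geq N$ and $\sup X < N$, then $\Hom_{D(B)}(H,X) = 0$.
\end{enumerate}

\subsection{Tor-bounded dg algebras}\label{partor}

\begin{definition}
A dg algebra $A$ is \emph{Tor-bounded} if there is an integer $c \geq 0$ such that $\sup A \leq c$ and
$$\sup (N \Lt_A N') \leq \sup N + \sup N' + c$$
for all bounded above right modules $N$ and left modules $N'$.
\end{definition}

Recall that $A$ is \emph{smooth} if it is compact as a bimodule, and \emph{proper} if $H^{\ast}(A)$ is finite dimensional.

\begin{proposition}\label{proptor}
\begin{enumerate}
\item A smooth dg algebra which is bounded above is Tor-bounded.
\item Tor-boundedness is invariant under Morita equivalence.
\item Let $S$ be a graded commutative algebra in degrees $\leq 0$, with zero differential. If $A$ is Tor-bounded, then so is $A \otimes S$, with the same constant.
\item An $R$-free dg $R$-algebra $\Gamma$ with Tor-bounded reduction is Tor-bounded.
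\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $N \Lt_A N' \cong (N \otimes N') \Lt_{A^e} A$. Since $A$ is compact over $A^e$, this is a summand of a finite extension of shifts of $N \otimes N'$, and the shifts do not depend on $N$ and $N'$.

(2) Let $A$ be Tor-bounded, let $F$ be a compact generator of $D(A)$, and put $\Gamma = \RHom_A(F,F)$ and $F^{\vee} = \RHom_A(F,A)$. Then $\Gamma$ is bounded above. Since $A$ lies in the thick subcategory generated by $F$, both $F$ and $F^{\vee}$ are compact over $\Gamma$. Hence the functors $- \Lt_{\Gamma} F$ and $F^{\vee} \Lt_{\Gamma} -$ raise $\sup$ by a bounded amount. Now use
$$N \Lt_{\Gamma} N' \cong (N \Lt_{\Gamma} F) \Lt_A (F^{\vee} \Lt_{\Gamma} N').$$

(3) We have $N \Lt_{A \otimes S} N' \cong (N \Lt_A N') \Lt_{S \otimes S} S$, and $S \otimes S$ lies in degrees $\leq 0$.

(4) By Lemma \ref{lempert}, $\Gamma$ is bounded above and $\Gamma \Lt_R k \cong \bar{\Gamma}$. Hence
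$$(N \Lt_{\Gamma} N') \Lt_R k \cong (N \Lt_R k) \Lt_{\bar{\Gamma}} (N' \Lt_R k).$$
The functor $- \Lt_R k$ does not raise $\sup$, so we conclude by Lemma \ref{lemnak} (1).
\end{proof}

\subsection{Uncurved twisted objects}
A \emph{cdg algebra} is a graded algebra $\Lambda$ with a derivation $d$ of degree one and an element $h \in \Lambda^2$ such that $d^2 = [h,-]$ and $dh = 0$. A \emph{cdg module} is a graded module with a compatible derivation satisfying $d^2 x = -xh$. A \emph{curved deformation} of a dg algebra $A$ is an $R$-free cdg $R$-algebra $\Lambda$ with $h \in \mm \Lambda$ and $\bar{\Lambda} = A$.

Consider a finite dimensional graded vector space $V$ and an element $\delta$ of degree one in $\End(V) \otimes \Lambda$. The \emph{twisted object} $(V \otimes \Lambda, d + \delta)$ has \emph{curvature} $h + d\delta + \delta^2$. It is a cdg module precisely when it is \emph{uncurved}, that is, when its curvature vanishes.

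\begin{definition}
A curved deformation $\Lambda$ is \emph{uncurvable} if there is an $R$-free cdg $\Lambda$-module whose reduction is a compact generator of $D(\bar{\Lambda})$.
\end{definition}

The next statement is a standard obstruction argument; compare \cite{Po}.

\begin{proposition}\label{propfinite}
If $\Lambda$ is uncurvable, there is an uncurved twisted object $M$ over $\Lambda$ such that $\bar{M}$ is both a twisted complex and a compact generator of $D(\bar{\Lambda})$.
\end{proposition}

\begin{proof}
Let $N$ be a module as in the definition. After replacing $N$ by $N \oplus N[1]$, we have a quasi-isomorphism $\bar{f}: F \lra \bar{N}$ from a twisted complex $F = (V \otimes \bar{\Lambda}, d + \bar{\delta})$. Lift $\bar{\delta}$ to $\delta$, and lift $\bar{f}$ to a graded $\Lambda$-linear map $f: V \otimes \Lambda \lra N$. Put
$$d_{\delta} = d + \delta, \qquad \kappa = h + d\delta + \delta^2, \qquad e = d_N f - f d_{\delta}.$$
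Then $[d_{\delta}, \kappa] = 0$ and $d_N e + e d_{\delta} = -f\kappa$.

Suppose that $\kappa$ and $e$ vanish modulo $\mm^i$, as they do for $i = 1$. The two identities say that $(\kappa, e)$ defines a cocycle, with coefficients in $\mm^i/\mm^{i+1}$, in the cone of $\bar{f}_{\ast}: \End(F) \lra \Hom(F, \bar{N})$. This cone is acyclic. Changing $(\delta, f)$ by a pair $(\alpha, \beta)$ which vanishes modulo $\mm^i$ changes the cocycle by the coboundary $(d\alpha, d\beta - \bar{f}\alpha)$. So we can make $\kappa$ and $e$ vanish modulo $\mm^{i+1}$. The process stops because $\mm$ is nilpotent.
\end{proof}

\subsection{Morita deformations}\label{parmorita}
Let $\CC(A)$ be the Hochschild complex of $A$, so that $\CC(A)[1]$ is a dg Lie algebra. We denote by $\MC(A;R)$ the set of gauge classes of Maurer--Cartan elements in $\CC(A)[1] \otimes \mm$, and we use the same notation for dg categories. A quasi-isomorphism of dg Lie algebras induces a bijection on such sets \cite{Ma}. A curved deformation $\Lambda$ of $A$ determines a class $[\Lambda] \in \MC(A;R)$.

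For an $A'$-$A$-bimodule $X$, let $\cc_X$ be the upper triangular dg category with two objects formed by $A'$, $A$ and $X$. Suppose that $X$ is a \emph{Morita bimodule}, meaning that $- \Lt_{A'} X$ is an equivalence. By a theorem of Keller \cite{Ke1} (see also \cite{KL}), the restrictions from $\CC(\cc_X)[1]$ to $\CC(A')[1]$ and to $\CC(A)[1]$ are then quasi-isomorphisms of dg Lie algebras. The resulting bijection
$$X_{\ast}: \MC(A';R) \lra \MC(A;R)$$
depends only on the class of $X$ in the derived category of bimodules, and is compatible with derived tensor products of Morita bimodules.

\begin{definition}
Let $A$ be bounded above. A \emph{Morita deformation} of $A$ over $R$ is a pair $(\Gamma, X)$ consisting of an $R$-free dg $R$-algebra $\Gamma$ and a Morita $\bar{\Gamma}$-$A$-bimodule $X$. Two such pairs are \emph{equivalent} if there is an $R$-linear Morita $\Gamma_1$-$\Gamma_2$-bimodule $Y$ with $(Y \Lt_R k) \Lt_{\bar{\Gamma}_2} X_2 \cong X_1$. The set of equivalence classes is denoted by $\Def(A;R)$.
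\end{definition}

By Lemma \ref{lempert}, $\Gamma$ is automatically homotopically flat over $R$. The map \eqref{theta} is defined by $\Theta(\Gamma, X) = X_{\ast}[\Gamma]$. It respects equivalence: if we take $Y$ semi-free, then $\cc_Y$ is a deformation of $\cc_{\bar{Y}}$, so $\bar{Y}_{\ast}[\Gamma_1] = [\Gamma_2]$.

Every dg algebra is quasi-isomorphic to a semi-free dg algebra, that is, a tensor algebra with a triangular differential. For these, the following well-known fact allows us to avoid higher operations.

\begin{lemma}\label{lemcdg}
If $A$ is a semi-free dg algebra, every element of $\MC(A;R)$ is the class of a curved deformation.
\end{lemma}

\begin{proof}
The bimodule $\Omega^1 = \ker(A \otimes A \lra A)$ is semi-free. Hence the projection from the bar resolution to $\cone(\Omega^1 \lra A \otimes A)$ is a homotopy equivalence. Applying $\Hom_{A^e}(-,A)$, we see that the cochains of arity zero together with the derivations form a quasi-isomorphic dg Lie subalgebra of $\CC(A)[1]$. Its Maurer--Cartan elements are curved deformations of $A$.
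\end{proof}

\section{Twisted complexes over Ore extensions}\label{parore}

This section contains the main construction, and the ring $R$ plays no role in it. We state the result in \S \ref{parstatement}. In \S \ref{parpsi} and \S \ref{parfam} we place the shifts of a free module in an algebraic family. In \S \ref{parexchange} we use such families to construct a module with many filtrations, and in \S \ref{pargen} we lift two of these filtrations and compare them.

\subsection{Ore extensions}\label{parstatement}
Let $r$ be an even integer. An \emph{Ore extension of degree $r$} of a dg algebra $\Gamma$ is a dg algebra $B = \Gamma[\partial]$ containing $\Gamma$, with an element $\partial$ of degree $r$ whose powers form a basis of $B$ as a left $\Gamma$-module, such that
$$w = d\partial \in \Gamma, \qquad \xi(a) = \partial a - a \partial \in \Gamma \quad (a \in \Gamma).$$
The span $B^{\leq i}$ of $1, \partial, \dots, \partial^i$ is a dg $\Gamma$-bimodule, and $B^{\leq i}/B^{\leq i-1} \cong \Gamma[-ri]$. So $B$ is semi-free over $\Gamma$ on either side. We have an exact sequence of dg $B$-bimodules
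\begin{equation}\label{eqres}
0 \lra B \otimes_{\Gamma} B[-r] \lra B \otimes_{\Gamma} B \lra B \lra 0,
\end{equation}
in which the first map sends $1 \otimes 1$ to $\partial \otimes 1 - 1 \otimes \partial$. Exactness is seen on the associated graded objects. For a right $B$-module $N$ and a left $B$-module $N'$, we obtain a triangle
\begin{equation}\label{eqtri}
N \Lt_{\Gamma} N'[-r] \lra N \Lt_{\Gamma} N' \lra N \Lt_B N' \lra.
\end{equation}

\begin{theorem}\label{thmore}
Let $B$ be an Ore extension of degree $r > 0$ of a Tor-bounded dg algebra $\Gamma$. There is a twisted complex over $B$ whose restriction to $\Gamma$ is a compact generator of $D(\Gamma)$.
\end{theorem}

For the rest of this section we fix $\Gamma$ and $B$ as in the theorem. Let $s$ be a central closed variable of degree zero. By Proposition \ref{proptor} (3), we can fix a constant $c$ which works for both $\Gamma$ and $\Gamma[s]$.

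\subsection{Pseudo-differential operators}\label{parpsi}
For $t \in k[s]$, let $\Psi_t$ be the graded space whose elements of degree $n$ are the formal series
$$\sum_{i \leq i_0} a_i \partial^{t+i}, \qquad a_i \in \Gamma[s]^{n - ri},$$
where $i_0 \in \Z$ depends on the series. The usual rules of the symbol calculus,
\begin{align*}
(a \partial^u)(b \partial^v) &= \sum_{j \geq 0} \binom{u}{j} a\, \xi^j(b)\, \partial^{u+v-j},\\
d(a \partial^u) &= d(a) \partial^u + (-1)^{|a|} \sum_{j \geq 1} \binom{u}{j} a\, \xi^{j-1}(w)\, \partial^{u-j},
\end{align*}
define products $\Psi_t \otimes \Psi_{t'} \lra \Psi_{t+t'}$ and differentials. Associativity, the Leibniz rule and $d^2 = 0$ hold. Indeed, each of them amounts to identities between coefficients which are polynomial in the exponents, and for non-negative integer exponents these are identities in $B$. Thus $E = \Psi_0$ is a dg algebra containing $B[s]$, and every $\Psi_t$ is an $E$-bimodule. We denote by $\hB \subseteq E$ the dg algebra of series with coefficients in $\Gamma$.

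Let $\Psi_t^{\leq i}$ consist of the series with $i_0 \leq i$, and define $\hB^{\leq i}$ in the same way. These are dg bimodules over $\Gamma[s]$ and $\Gamma$ respectively. The filtration is complete, with subquotients $\Gamma[s][-ri]$ and $\Gamma[-ri]$ respectively. Hence
\begin{equation}\label{eqbound}
\sup \Psi_t^{\leq i} \leq c + ri, \qquad \sup \hB^{\leq i} \leq c + ri.
\end{equation}
We note three consequences of the construction.
\begin{enumerate}
\item Since $\hB = B \oplus \hB^{\leq -1}$ as a complex, we have $\sup(\hB/B) \leq c - r$.
\item The inclusion $\hB[s] \lra E$ is a quasi-isomorphism. Indeed, for every $i$ it induces an isomorphism modulo the terms of order $\leq i$, and we can let $i$ tend to $-\infty$ in \eqref{eqbound}. We identify $D(E)$ with $D(\hB[s])$.
\item For $a \in \Z$, the element $s - a$ acts injectively on $\Psi_{-s}$, and comparing degrees gives an isomorphism of $\hB$-bimodules
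\begin{equation}\label{eqshift}
\Psi_{-s}/(s-a)\Psi_{-s} \cong \hB[-ra].
\end{equation}
\end{enumerate}

The next proposition is the only place in this section where the bound on tensor products is used.

\begin{proposition}\label{proptensor}
For $t, t' \in k[s]$, the multiplication $\Psi_t \Lt_{B[s]} \Psi_{t'} \lra \Psi_{t+t'}$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Put $\Gamma' = \Gamma[s]$. With a central closed variable $\hbar$ of degree zero, form the Rees objects
$$\tilde{B} = \bigoplus_{i \geq 0} B^{\leq i}[s] \hbar^i, \qquad \tilde{\Psi}_t = \bigoplus_{i \in \Z} \Psi_t^{\leq i} \hbar^i.$$
We call the additional grading by $i$ the weight. Let $\Omega = \bigoplus_i \Omega_i$ be the cone of
\begin{equation}\label{eqrees}
\tilde{\Psi}_t \Lt_{\tilde{B}} \tilde{\Psi}_{t'} \lra \tilde{\Psi}_{t+t'}.
\end{equation}
Since $\hbar$ acts injectively on the Rees objects, the derived reduction of \eqref{eqrees} modulo $\hbar$ is the multiplication
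$$\Gamma'[\partial^{\pm 1}] \Lt_{\Gamma'[\partial]} \Gamma'[\partial^{\pm 1}] \lra \Gamma'[\partial^{\pm 1}],$$
where $\partial$ is now central and closed. This is a quasi-isomorphism. Hence $\hbar: \Omega_i \lra \Omega_{i+1}$ is a quasi-isomorphism for every $i$.

The inclusions $\Gamma' \subseteq \Gamma'[\hbar] \subseteq \tilde{B}$ are Ore extensions, with variables $\hbar$ and $\partial \hbar$ of weight one. Apply \eqref{eqtri} to both. We find that the weight $i$ part of the source of \eqref{eqrees} is an iterated extension of four complexes, each of which is a shift of
$$\bigoplus_{j + l = i'} \Psi_t^{\leq j} \Lt_{\Gamma'} \Psi_{t'}^{\leq l} \qquad \text{for some } i' \in \{i-2, i-1, i\}.$$
The shifts do not depend on $i$. By \eqref{eqbound} and Tor-boundedness, the displayed complex has $\sup \leq ri' + 3c$. So there is a constant $c'$ with $\sup \Omega_i \leq ri + c'$ for all $i$. As $r > 0$ and all the $\Omega_i$ are quasi-isomorphic, $\Omega$ is acyclic. Inverting $\hbar$ gives the result.
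\end{proof}

\begin{corollary}\label{corinv}
\begin{enumerate}
\item For every dg $E$-module $N$ we have $N \Lt_{B[s]} E \cong N$.
\item The functor $- \Lt_E \Psi_t$ is an autoequivalence of $D(E)$, with inverse $- \Lt_E \Psi_{-t}$. In particular, $\Psi_t$ is compact in $D(E)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) follows from the case $t = t' = 0$ of Proposition \ref{proptensor} by applying $N \Lt_E -$. By (1), the derived tensor products of $E$-modules over $B[s]$ and over $E$ agree. So the multiplication $\Psi_t \Lt_E \Psi_{t'} \lra \Psi_{t+t'}$ is a quasi-isomorphism of bimodules, and (2) follows.
\end{proof}

\subsection{Families}\label{parfam}
For a dg module $U$ over $B[s]$ or $\hB[s]$ and $a \in \Z$, we put $U_a = U \Lt_{k[s]} k[s]/(s-a)$. If $U$ is a twisted complex, we take $U_a = U/(s-a)U$, which is a twisted complex with cells in the same degrees as those of $U$. For a finite set $I \subseteq \Z$ we put $U_I = \bigoplus_{a \in I} U_a$.

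A \emph{filtration} of an object $X$ of a triangulated category is a sequence of morphisms $0 = X_0 \lra X_1 \lra \dots \lra X_n = X$. The cone of $X_{l-1} \lra X_l$ is the \emph{piece in position $l$}, and it is allowed to be zero. Filtrations can be added, and they can be refined using the octahedral axiom.

\begin{proposition}\label{propG}
There is a finite direct sum $G$ of shifts of $\hB$ with the following property. For every twisted complex $J$ over $\hB$, the object $J \oplus J[1]$ of $D(\hB)$ has a filtration whose pieces are direct summands of $G$.
\end{proposition}

\begin{proof}
By Corollary \ref{corinv} (2), $\Psi_{-s} \oplus \Psi_{-s}[1]$ is isomorphic to a twisted complex over $\hB[s]$. Let the degrees of its cells lie between $-L$ and $L$. Write an arbitrary integer as $n = ra + e$ with $0 \leq e < r$. Specializing at $a$, using \eqref{eqshift} and shifting by $-e$, we see that $\hB[-n] \oplus \hB[-n+1]$ is isomorphic to a twisted complex with cells in degrees between $-L$ and $L + r$. The object $J \oplus J[1]$ has a filtration with pieces of the form $\hB[-n] \oplus \hB[-n+1]$. So we can take $G = \bigoplus_{j = -L}^{L+r} \hB[-j]$.
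\end{proof}

We fix such a $G$.

\begin{proposition}\label{propfamily}
There exist
\begin{enumerate}
\item a twisted complex $Y$ over $B[s]$ which has $B[s]$ as a direct summand;
\item a twisted complex over $\hB[s]$ of the form $U = U' \oplus U'[1]$, where $U'$ is a twisted complex;
\item an object $G' \in D(\hB)$ which has $G$ as a direct summand,
\end{enumerate}
such that for every $a \in \Z$ we have an isomorphism in $D(\hB)$
\begin{equation}\label{eqfamily}
Y_a[-ra] \otimes_B \hB \cong G' \oplus U_a.
\end{equation}
\end{proposition}

\begin{proof}
The $E$-module $N = G \otimes_{\hB} \Psi_s$ is compact by Corollary \ref{corinv} (2). As a $B[s]$-module, it is a filtered homotopy colimit of twisted complexes $Y^{\alpha}$. By Corollary \ref{corinv} (1), $N$ is the homotopy colimit of the $E$-modules $Y^{\alpha} \otimes_{B[s]} E$. So it is a direct summand of one of them, say $Y^0 \otimes_{B[s]} E$. We may add a direct summand $B[s]$ to $Y^0$. Applying $- \Lt_E \Psi_{-s}$, we obtain
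$$Y^0 \otimes_{B[s]} \Psi_{-s} \cong G[s] \oplus W$$
in $D(\hB[s])$, where $G[s] = G \otimes k[s]$ and $W$ is compact. Choose a twisted complex $U'$ isomorphic to $W \oplus W[1]$. Put $Y = Y^0 \otimes V$ and $G' = G \otimes V$ for $V = (k \oplus k[1])^{\otimes 2}$. Then $Y \otimes_{B[s]} \Psi_{-s} \cong G'[s] \oplus U$. Specializing at $a$ and using \eqref{eqshift} gives \eqref{eqfamily}.
\end{proof}

We fix $Y$, $U$ and $G'$, and for a finite set $I \subseteq \Z$ we put
$$P(I) = \bigoplus_{a \in I} Y_a[-ra], \qquad T(I) = P(I) \otimes_B \hB \cong (G')^{\oplus |I|} \oplus U_I.$$
The degree of every cell of $P(I)$ differs from $ra$, for some $a \in I$, by at most a constant which does not depend on $I$.

\subsection{Exchanging filtrations}\label{parexchange}
The objects $T(I)$ depend on $I$. Nevertheless, a suitable iterated extension of them does not.

\begin{proposition}\label{propexchange}
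There exist an integer $m \geq 1$ and an object $Z \in D(\hB)$ with the following property. For arbitrary sets $I_1, \dots, I_{2m}$ of $m$ integers each, $Z$ has a filtration with the piece $T(I_l)$ in position $l$, for $1 \leq l \leq 2m$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemline} below to $U'$, and add to each triangle its shift by one. We obtain objects $J$ and $J^{\vee}$, and for every $m$ objects $X_m$ and $X_m^{\vee}$, with triangles
\begin{equation}\label{eqtwo}
J \lra X_m \lra U_I \lra, \qquad U_I \lra X^{\vee}_m \lra J^{\vee} \lra
\end{equation}
for every set $I$ of $m$ integers. The objects $J$ and $J^{\vee}$ do not depend on $m$, and each is the sum of a twisted complex and its shift by one. By Proposition \ref{propG}, we can therefore choose $m$ such that $J$ and $J^{\vee}$ have filtrations with pieces $J_1, \dots, J_m$ and $J^{\vee}_1, \dots, J^{\vee}_m$, all of which are direct summands of $G'$. Choose complements
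$$(G')^{\oplus m} \cong J_l^{\oplus m} \oplus C_l \cong (J^{\vee}_l)^{\oplus m} \oplus C^{\vee}_l \qquad (1 \leq l \leq m)$$
and put
$$Z = X_m^{\oplus m} \oplus (X_m^{\vee})^{\oplus m} \oplus \bigoplus_{l = 1}^m (C_l \oplus C_l^{\vee}).$$

Let $I_1, \dots, I_{2m}$ be given. We filter the summands of $Z$ as follows, with $1 \leq i, l \leq m$. All pieces which are not mentioned are zero.
\begin{enumerate}
\item By the first triangle in \eqref{eqtwo}, the $i$-th copy of $X_m$ has a filtration with $J_l$ in position $l$ for every $l$, and $U_{I_{m+i}}$ in position $m + i$.
\item By the second triangle, the $i$-th copy of $X_m^{\vee}$ has a filtration with $U_{I_i}$ in position $i$, and $J^{\vee}_l$ in position $m + l$ for every $l$.
\item We place $C_l$ in position $l$ and $C^{\vee}_l$ in position $m + l$.
\end{enumerate}
In the sum of these filtrations, the pieces in positions $l$ and $m + l$ are
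$$J_l^{\oplus m} \oplus C_l \oplus U_{I_l} \cong T(I_l) \quad \text{and} \quad (J_l^{\vee})^{\oplus m} \oplus C^{\vee}_l \oplus U_{I_{m+l}} \cong T(I_{m+l}). \qedhere$$
\end{proof}

\begin{lemma}\label{lemline}
Let $U'$ be a twisted complex over $\hB[s]$. There exist twisted complexes $J$ and $J^{\vee}$ over $\hB$, and for every $m \geq 1$ dg $\hB$-modules $X_m$ and $X_m^{\vee}$, such that for every set $I$ of $m$ integers there are exact sequences of dg modules
$$0 \lra J \lra X_m \lra U'_I \lra 0, \qquad 0 \lra U'_I \lra X_m^{\vee} \lra J^{\vee} \lra 0.$$
\end{lemma}

\begin{proof}
Choose a basis $e_1, \dots, e_q$ of $U'$ with $de_j = \sum_{i < j} e_i b_{ij}$ and $b_{ij} \in \hB[s]$. Choose integers $n_1 \geq \dots \geq n_q \geq 0$ such that $b_{ij}$ has degree at most $n_i - n_j$ in $s$. Then the differential of $U'$ extends to the sheaf
$$\mathcal{U} = \bigoplus_j e_j \hB \otimes \mathcal{O}(n_j)$$
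on the projective line $\mathbb{P}^1$ with affine coordinate $s$. For $i = 0,1$ and $l \in \Z$, write
$$\mathcal{H}^i(l) = \bigoplus_j e_j \hB \otimes H^i(\mathbb{P}^1, \mathcal{O}(n_j + l)).$$
With the induced differential, this is a twisted complex over $\hB$.

The polynomial $p = \prod_{a \in I} (s - a)$ is a section of $\mathcal{O}(m)$. Multiplication by $p$ is an injection $\mathcal{U}(l) \lra \mathcal{U}(l+m)$. Its cokernel is supported on $I$ and has sections $U'/pU' \cong U'_I$. Fix $\nu > n_1$. Then $\mathcal{H}^1(0) = 0$ and $\mathcal{H}^0(-\nu) = 0$. The sheaf cohomology sequences for $l = 0$ and $l = -\nu - m$ are the required sequences, with
$$J = \mathcal{H}^0(0), \quad X_m = \mathcal{H}^0(m), \quad X^{\vee}_m = \mathcal{H}^1(-\nu - m), \quad J^{\vee} = \mathcal{H}^1(-\nu). \qedhere$$
\end{proof}

\subsection{Compact generators}\label{pargen}
We now return from $\hB$ to $B$. Recall that $Y_0$, the specialization of $Y$ at $s = 0$, has $B$ as a direct summand.

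\begin{proposition}\label{propcap}
For every $N \in \Z$ there is a twisted complex $Q_N$ over $B$ such that:
\begin{enumerate}
\item $Q_N$ contains $Y_0$ as a dg submodule, and $Q_N/Y_0$ is a twisted complex with cells in degrees $\geq N$;
\item $Q_N$ is compact in $D(\Gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m$ and $Z$ be as in Proposition \ref{propexchange}. Choose sets
$$I_1, \dots, I_{2m}, I'_1, \dots, I'_{2m}$$
of $m$ integers each, in this order. We require that $0 \in I_1$, that all the other elements are large and positive, and that each set lies far to the right of the preceding one. Precisely, all cells of $Y_a[-ra]$ for the chosen $a \neq 0$ must have degree $> N$, and the cells belonging to each set must exceed those belonging to the preceding sets in degree by more than $c$.

Let $Z_1 \lra \dots \lra Z_{2m} = Z$ be a filtration with pieces $T(I_1), \dots, T(I_{2m})$. We construct twisted complexes $P_l$ over $B$ with $P_l \otimes_B \hB \cong Z_l$. Put $P_1 = P(I_1)$. The object $Z_l$ is the cone of a morphism $T(I_l)[-1] \lra Z_{l-1}$. By Lemma \ref{lemlift}, this morphism comes from a closed morphism $P(I_l)[-1] \lra P_{l-1}$, and we let $P_l$ be its cone. We arrive at a twisted complex $P = P_{2m}$ with $P \otimes_B \hB \cong Z$.

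The same construction with the sets $I'_l$ gives a twisted complex $P'$ with $P' \otimes_B \hB \cong Z$. By Lemma \ref{lemlift} again, the isomorphism $P' \otimes_B \hB \cong P \otimes_B \hB$ comes from a closed morphism $P' \lra P$. Let $Q_N$ be its cone. It satisfies (1) by construction. Since $Q_N \otimes_B \hB$ is acyclic, (2) follows from Lemma \ref{lemcompact}.
\end{proof}

\begin{lemma}\label{lemlift}
Let $P$ and $P'$ be twisted complexes over $B$. Suppose that the degree of every cell of $P'$ exceeds the degree of every cell of $P$ by more than $c$. Then the map
$$\Hom_{D(B)}(P', P) \lra \Hom_{D(\hB)}(P' \otimes_B \hB, P \otimes_B \hB)$$
is surjective.
\end{lemma}

\begin{proof}
The target equals $\Hom_{D(B)}(P', P \otimes_B \hB)$. So the cokernel embeds in $\Hom_{D(B)}(P', P \otimes_B (\hB/B))$. This group vanishes by \S \ref{partw} (3), because $\sup(\hB/B) \leq c - r$.
\end{proof}

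\begin{lemma}\label{lemcompact}
Let $Q$ be a twisted complex over $B$ such that $\hat{Q} = Q \otimes_B \hB$ is acyclic. Then $Q$ is compact in $D(\Gamma)$.
\end{lemma}

\begin{proof}
Choose a basis $e_1, \dots, e_q$ of $Q$ and integers $n_1 \geq \dots \geq n_q \geq 0$ with $de_j \in \bigoplus_{i < j} e_i B^{\leq n_i - n_j}$. Then
$$Q^{\circ} = \bigoplus_j e_j B^{\leq n_j} \subseteq Q, \qquad \hat{Q}^{\circ} = \bigoplus_j e_j \hB^{\leq n_j} \subseteq \hat{Q}$$
are dg $\Gamma$-submodules, and $Q^{\circ}$ is a twisted complex over $\Gamma$. The projection $Q \lra Q/Q^{\circ} \cong \hat{Q}/\hat{Q}^{\circ}$ factors through $\hat{Q}$, so it vanishes in $D(\Gamma)$. Hence $Q$ is a direct summand of $Q^{\circ}$ in $D(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmore}]
We work in $D(\Gamma)$. By Proposition \ref{propcap}, we have triangles
$$H_N \lra Y_0 \lra Q_N \lra$$
in which $Q_N$ is compact, and hence bounded above. Since $r > 0$, the module $H_N = (Q_N/Y_0)[-1]$ is semi-free over $\Gamma$ with generators in degrees $\geq N$.

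Differentiation with respect to $\partial$ is a morphism of dg $\Gamma$-modules $B \lra B[-r]$. It is surjective with kernel $\Gamma$, because $k$ has characteristic zero. Extend it by zero on a complement of $B$ to a morphism $u: Y_0 \lra Y_0[-r]$. Then $\Gamma$ is a direct summand of the fibre $F$ of $u$.

Choose $N' > c$, and then $N > \max(c, r + \sup Q_{N'})$. The composition
$$H_N \lra Y_0 \overset{u}{\lra} Y_0[-r] \lra Q_{N'}[-r]$$
vanishes by \S \ref{partw} (3). So $u$ lifts to a morphism $H_N \lra H_{N'}[-r]$. The $3 \times 3$ lemma gives a triangle $H \lra F \lra Q' \lra$, where $H$ is the fibre of this lift and $Q'$ is the fibre of a morphism $Q_N \lra Q_{N'}[-r]$. We have $\Hom(H, \Gamma) = 0$, again by \S \ref{partw} (3). Hence the split epimorphism $F \lra \Gamma$ factors through $Q'$, and $\Gamma$ is a direct summand of $Q'$. This shows that $Q_N \oplus Q_{N'}$ is a compact generator of $D(\Gamma)$.
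\end{proof}

\section{Removing curvature}\label{parremove}

In this section we apply Theorem \ref{thmore} to deformations. We first prove that curved deformations of Tor-bounded dg algebras are uncurvable (\S \ref{parclosure}--\S \ref{parone}). We then draw the consequences for Morita deformations (\S \ref{parbij}) and for the curvature compensating deformations of \cite{DL} (\S \ref{parcc}).

\subsection{The acyclic closure}\label{parclosure}
We recall the theorem of Tate \cite{Ta} and Gulliksen \cite{Gu} on the acyclic closure of $k$ over $R$; see also \cite[\S 6.3]{Av}. In characteristic zero it reads as follows. There is a free graded commutative $k$-algebra $S = k[x_1, x_2, \dots]$, on variables of negative degree with finitely many in each degree, and an $R$-linear dg algebra structure on $R_{\infty} = R \otimes S$, such that the augmentation $R_{\infty} \lra k$ is a quasi-isomorphism and
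\begin{equation}\label{eqmin}
dx_n \in \mm \otimes k[x_1, \dots, x_{n-1}] \qquad \text{for all } n.
\end{equation}
Put $S_n = k[x_1, \dots, x_n]$ and $R_n = R \otimes S_n$, and let $S_{\infty} = S$. For a curved deformation $\Lambda$ of $A$ and $0 \leq n \leq \infty$, put $\Lambda_n = \Lambda \otimes_R R_n$. By \eqref{eqmin}, $\Lambda_n$ is a curved deformation of $A \otimes S_n$, where $S_n$ has zero differential.

\begin{theorem}\label{thmmain}
Let $\Lambda$ be a curved deformation over $R$ of a Tor-bounded dg algebra $A$. There is an uncurved twisted object over $\Lambda$ whose reduction is a twisted complex and a compact generator of $D(A)$.
\end{theorem}

\begin{proof}
By Proposition \ref{propinfty} below, $\Lambda_{\infty}$ is uncurvable. Let $M$ be a twisted object over $\Lambda_{\infty}$ as in Proposition \ref{propfinite}. Its matrix $\delta$ involves finitely many variables, so it defines an uncurved twisted object $M_n$ over some $\Lambda_n$. The reduction $\bar{M}_n$ is the base change of $\bar{M}$ along the map $A \otimes S \lra A \otimes S_n$ which kills the remaining variables. Base change preserves compact generators, so $\Lambda_n$ is uncurvable. By Proposition \ref{propstep} and descending induction, $\Lambda_0 = \Lambda$ is uncurvable. We conclude by Proposition \ref{propfinite}.
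\end{proof}

In the next two subsections, $A$ and $\Lambda$ are as in the theorem.

\subsection{Adjoining all variables}
For a graded vector space $V$, we write $V \hot S = \prod_{j \geq 0} V \otimes S^{-j}$, where the product is taken in each total degree.

\begin{proposition}\label{propinfty}
The curved deformation $\Lambda_{\infty}$ is uncurvable.
\end{proposition}

\begin{proof}
Let $\nn_0 \supseteq \nn_1 \supseteq \dots$ be the ideals of Lemma \ref{lemideals} below. The completion of $\Lambda_{\infty}$ with respect to them is the $R$-free cdg algebra $\hat{\Lambda} = \Lambda \hot S$. Let $F^i \subseteq \hat{\Lambda}$ be the completion of $\Lambda \otimes_R \nn_i$. Then $\hat{\Lambda}/F^0 = A$, the products $F^0 F^i$ and $F^i F^0$ lie in $F^{i+1}$, and $F^i/F^{i+1} = A \otimes \nn_i/\nn_{i+1}$ is an acyclic complex.

We first find $\delta \in F^0$ of degree one with $h + d\delta + \delta^2 = 0$. Suppose that $\kappa = h + d\delta + \delta^2$ lies in $F^i$, as it does for $\delta = 0$ and $i = 0$. Since $d\kappa + [\delta, \kappa] = 0$, the class of $\kappa$ in $F^i/F^{i+1}$ is a cocycle, and hence a coboundary. Changing $\delta$ by an element of $F^i$, we can thus achieve $\kappa \in F^{i+1}$. The limit of this process is the required $\delta$.

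Now $N = (\hat{\Lambda}, d + \delta)$ is an $R$-free cdg $\Lambda_{\infty}$-module. Further, $\tilde{A} = (\hat{\Lambda}, d + [\delta, -])$ is a dg algebra. The projection $\tilde{A} \lra A$ is a quasi-isomorphism, because its kernel $F^0$ has a complete filtration with acyclic subquotients. It remains to show that $\bar{N}$ is a compact generator of $D(A \otimes S)$.

The reduction $\bar{\delta}$ lies in $A \hot S^{<0}$. Consider the following four differentials on the graded algebra $A \hot S$:
\begin{align*}
\hat{A}&: x \longmapsto dx, & A'&: x \longmapsto dx + [\bar{\delta}, x],\\
L&: x \longmapsto dx + \bar{\delta} x, & L^{\vee}&: x \longmapsto dx - (-1)^{|x|} x \bar{\delta}.
\end{align*}
Here $\hat{A}$ and $A'$ are dg $S$-algebras, $L = \bar{N}$ is an $A'$-$\hat{A}$-bimodule, and $L^{\vee}$ is an $\hat{A}$-$A'$-bimodule. By Lemma \ref{lempert}, all four are bounded above, and $- \Lt_S k$ turns each of them into $A$.

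The natural maps of dg $S$-algebras $A \otimes S \lra \hat{A}$ and $\tilde{A} \otimes S \lra A'$ become quasi-isomorphisms after applying $- \Lt_S k$. So they are quasi-isomorphisms by Lemma \ref{lemnak} (2). By Proposition \ref{proptor}, $\hat{A}$ and $A'$ are Tor-bounded. Consequently the multiplications
$$L \Lt_{\hat{A}} L^{\vee} \lra A', \qquad L^{\vee} \Lt_{A'} L \lra \hat{A}$$
are maps between bounded above $S$-modules. After applying $- \Lt_S k$, both become $A \Lt_A A \lra A$. By Lemma \ref{lemnak} (2), both are quasi-isomorphisms. Thus $L$ is a Morita bimodule, and in particular a compact generator of $D(\hat{A}) \cong D(A \otimes S)$.
\end{proof}

The following lemma is a form of the familiar factorization into acyclic small extensions; compare \cite{Pr}.

\begin{lemma}\label{lemideals}
Let $\nn$ be the kernel of $R_{\infty} \lra k$. There are dg ideals $\nn = \nn_0 \supseteq \nn_1 \supseteq \dots$ such that $\nn \nn_i \subseteq \nn_{i+1}$, the quotients $\nn_i/\nn_{i+1}$ are acyclic and finite dimensional, and in each given degree $\nn_i$ vanishes for large $i$.
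\end{lemma}

\begin{proof}
The ideal $\nn$ is acyclic. Suppose we have constructed an acyclic dg ideal $\nn_i$. If it is zero, put $\nn_{i+1} = 0$. Otherwise let $q$ be the highest degree in which it is non-zero, and choose a non-zero linear form $\lambda$ on $\nn_i^q$ which vanishes on $\mm \nn_i^q$. Since $d: \nn_i^{q-1} \lra \nn_i^q$ is surjective, $\lambda d \neq 0$. Put
$$\nn_{i+1} = \nn_i^{\leq q-2} \oplus \ker(\lambda d) \oplus \ker(\lambda).$$
This is a subcomplex with acyclic quotient of dimension two, so it is acyclic. The part of $\nn \nn_i$ in degree $q$ is $\mm \nn_i^q$, and $d$ maps its part in degree $q-1$ into $\mm \nn_i^q$. Hence $\nn \nn_i \subseteq \nn_{i+1}$, which also shows that $\nn_{i+1}$ is an ideal. Each step lowers the dimension of the highest component, and the components of $R_{\infty}$ are finite dimensional. This gives the last claim.
\end{proof}

\subsection{Removing one variable}\label{parone}

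\begin{proposition}\label{propstep}
Let $1 \leq n < \infty$. If $\Lambda_n$ is uncurvable, then so is $\Lambda_{n-1}$.
\end{proposition}

\begin{proof}
Let $M = (V \otimes \Lambda_n, d + \delta)$ be as in Proposition \ref{propfinite}. Put $y = x_n$ and $C = A \otimes S_{n-1}$, so that $\bar{M}$ is a compact generator over $\bar{\Lambda}_n = C \otimes k[y]$.

If $y$ has odd degree, then $\bar{\Lambda}_n$ is the direct sum of $C$ and a shift of $C$ as a dg $C$-module. So the restriction of $\bar{M}$ to $C$ is a compact generator, and the restriction of $M$ to $\Lambda_{n-1}$ is the required module.

Suppose now that $y$ has even degree $-r$, with $r > 0$. The dg algebra $\Gamma = \End_{\Lambda_n}(M)$ is $R$-free, and $\bar{\Gamma} = \End(\bar{M})$ is Morita equivalent to $A \otimes S_n$. By Proposition \ref{proptor}, $\Gamma$ is Tor-bounded. The derivation $\partial/\partial y$ of $\Lambda_n = \Lambda_{n-1}[y]$ commutes with $d$, because $dy \in R_{n-1}$. Let
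$$\partial = 1 \otimes \partial/\partial y \in \End_{\Lambda_{n-1}}(M).$$
This element has degree $r$ and satisfies $[\partial, y] = 1$. The operators $[\partial, a]$ for $a \in \Gamma$ and $[d + \delta, \partial]$ are $\Lambda_n$-linear, so they lie in $\Gamma$. Taking repeated commutators with $y$ shows that the powers of $\partial$ are linearly independent over $\Gamma$. So $\Gamma$ and $\partial$ generate a dg subalgebra $B \subseteq \End_{\Lambda_{n-1}}(M)$ which is an Ore extension of degree $r$.

Let $Q$ be a twisted complex over $B$ as in Theorem \ref{thmore}. Then $Q \otimes_B M$ is an $R$-free cdg $\Lambda_{n-1}$-module, with reduction $Q \otimes_B \bar{M}$. We show that this reduction is a compact generator of $D(C)$.

Put $L = Q \otimes_{\Gamma} \bar{M}$. This tensor product is derived, as $Q$ is semi-free over $\Gamma$. Since $Q$ and $\Gamma$ generate the same thick subcategory of $D(\Gamma)$, the modules $L$ and $\bar{M}$ generate the same thick subcategory of $D(C \otimes k[y])$. So $L$ is a compact generator of this category, and in particular it is bounded above. The sequence \eqref{eqres} splits as a sequence of graded right $B$-modules, so it gives an exact sequence of dg $C$-modules
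$$0 \lra L[-r] \overset{D}{\lra} L \lra Q \otimes_B \bar{M} \lra 0,$$
where $D(q \otimes x) = q\partial \otimes x - q \otimes \partial x$.

We have $[D, y] = -1$. Since $D$ has positive degree, it is locally nilpotent on $H = H^{\ast}(L)$. In characteristic zero these two properties imply that $H = \ker(D) \otimes k[y]$, with $D$ acting as $-\partial/\partial y$; the projection onto $\ker(D)$ is $\sum_j y^j D^j/j!$. Thus $D$ is surjective on $H$, the element $y$ is injective on $H$, and $\ker(D) \cong H/yH$. It follows that the composition
$$\mathrm{fibre}(D: L \lra L[r]) \lra L \lra L \Lt_{k[y]} k$$
is a quasi-isomorphism of dg $C$-modules. Its source is a shift of $Q \otimes_B \bar{M}$. Its target is the base change of a compact generator, so it is a compact generator of $D(C)$.
\end{proof}

This completes the proof of Theorem \ref{thmmain}.

\subsection{Deformations of smooth and proper dg algebras}\label{parbij}

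\begin{theorem}\label{thmbij}
Let $A$ be a Tor-bounded dg algebra. For every $R$, the map
$$\Theta: \Def(A;R) \lra \MC(A;R)$$
is a bijection.
\end{theorem}

\begin{proof}
Both sides are Morita invariant, so we may assume that $A$ is a semi-free dg algebra. By Lemma \ref{lemcdg}, an element of $\MC(A;R)$ is the class of a curved deformation $\Lambda$. Let $M$ be as in Theorem \ref{thmmain} and put $\Gamma = \End_{\Lambda}(M)$. This is an $R$-free dg $R$-algebra, and $\bar{M}$ is a Morita $\bar{\Gamma}$-$A$-bimodule. The upper triangular cdg category formed by $\Gamma$, $\Lambda$ and $M$ is a curved deformation of $\cc_{\bar{M}}$. Hence $\Theta(\Gamma, \bar{M}) = [\Lambda]$, and $\Theta$ is surjective.

For injectivity we follow \cite{KL}. Suppose that $(\Gamma_1, X_1)$ and $(\Gamma_2, X_2)$ have the same image. Choose a Morita $\bar{\Gamma}_1$-$\bar{\Gamma}_2$-bimodule $X$ with $X \Lt_{\bar{\Gamma}_2} X_2 \cong X_1$. Then $X_{\ast}[\Gamma_1] = [\Gamma_2]$. So there is a Maurer--Cartan element for $\cc_X$ whose restrictions are gauge equivalent to the elements defining $\Gamma_1$ and $\Gamma_2$. We may work with normalized cochains, which form quasi-isomorphic dg Lie subalgebras. The restriction $\CC(\cc_X) \lra \CC(\bar{\Gamma}_1) \times \CC(\bar{\Gamma}_2)$ is surjective, so the gauge transformations can be lifted. We may therefore assume that the restrictions are equal to the given elements.

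The remaining components of the Maurer--Cartan element make $X \otimes R$ into a strictly unital $A_{\infty}$-bimodule over $\Gamma_1$ and $\Gamma_2$. Its two-sided bar construction over $R$ is an $R$-free dg bimodule $Y$, whose reduction is the bar resolution of $X$. The complex $X$ is bounded above, being compact over $\bar{\Gamma}_2$. So $Y \Lt_R k \cong X$ by Lemma \ref{lempert}. By Lemma \ref{lemgen}, $Y$ is a compact generator of $D(\Gamma_2)$, and $\Gamma_1 \lra \RHom_{\Gamma_2}(Y,Y)$ becomes a quasi-isomorphism after applying $- \Lt_R k$. By Lemma \ref{lemnak} (1), it is a quasi-isomorphism. Thus $Y$ is an equivalence of Morita deformations.
\end{proof}

\begin{corollary}\label{corsmooth}
Let $A$ be a smooth and proper dg algebra over a field of characteristic zero.
\begin{enumerate}
\item For every $R$, the map $\Theta$ is a bijection. In particular,
$$\Def(A; k[\epsilon]) \cong \HH^2(A).$$
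\item Every Morita deformation of $A$ over $R$ is smooth and proper over $R$.
\item The functor $\Def(A;-)$ has a complete obstruction theory with values in $\HH^3(A)$, and it has a hull in the sense of Schlessinger.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) follows from Theorem \ref{thmbij} and Proposition \ref{proptor} (1).

(2) Let $(\Gamma, X)$ be a Morita deformation. Then $\bar{\Gamma}$ is smooth and proper, since both properties are Morita invariant. By Lemma \ref{lempert}, $\Gamma$ is a perfect complex of $R$-modules. By Lemma \ref{lemgen}, it is compact over $\Gamma^{\mathrm{op}} \otimes_R \Gamma$.

(3) The map $\Theta$ is compatible with base change in $R$, and $\HH^2(A)$ is finite dimensional. So the statements follow from the corresponding ones for the Maurer--Cartan functor of a dg Lie algebra \cite{Ma}.
\end{proof}

\subsection{Curvature compensating deformations}\label{parcc}
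Let $\phi$ be a Hochschild $2$-cocycle of $A$. It induces a cocycle on the dg category of twisted complexes over $A$, whose component of arity zero at $F$ defines the characteristic class $\chi_F(\phi) \in \Hom_{D(A)}(F, F[2])$ of \cite{Lo}. The curvature compensating deformation of \cite{DL} has an object lying over $F$ precisely when $\chi_F(\phi) = 0$.

\begin{corollary}
Let $A$ be Tor-bounded, for instance smooth and proper. For every Hochschild $2$-cocycle $\phi$, there is a twisted complex $F$ which is a compact generator of $D(A)$ and satisfies $\chi_F(\phi) = 0$. Thus the twisted complexes which survive in the curvature compensating deformation generate $D(A)$.
\end{corollary}

\begin{proof}
The statement depends only on the class of $\phi$ and is invariant under quasi-isomorphisms. By Lemma \ref{lemcdg}, we may assume that $\phi$ describes a curved deformation $(A[\epsilon], d + \phi_1 \epsilon, \phi_0 \epsilon)$. Theorem \ref{thmmain} gives an uncurved twisted object with matrix $\delta + \psi \epsilon$, whose reduction $F$ is a compact generator. The coefficient of $\epsilon$ in its curvature is
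$$\phi_0 + \phi_1(\delta) + d\psi + [\delta, \psi] = 0.$$
So the cocycle $\phi_0 + \phi_1(\delta)$, which represents $\chi_F(\phi)$, is a coboundary in $\End(F)$.
\end{proof}

\begin{remark}
The graded field $k[u,u^{-1}]$ is smooth, so the example of \cite{KL} shows that boundedness cannot be omitted from these results. Note also that the generator in Theorem \ref{thmmain} depends on the deformation. We do not claim that a formal deformation over a complete local ring has a single generator which lifts to all orders.
\end{remark}

\section{Appendix: Nakayama lemmas}\label{parappendix}

In this appendix we prove the elementary statements about reduction which are used in \S \ref{parcurved} and \S \ref{parremove}. The graded algebra $S$ is the one from \S \ref{parclosure}, with zero differential.

\subsection{Complexes}
Let $V$ be a complex of vector spaces. We filter $V \otimes R$ by the powers of $\mm$, and $V \hot S$ by the degree in $S$. Both filtrations are complete.

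\begin{lemma}\label{lempert}
Let $V$ be bounded above. Let $(\Sigma, X)$ be $(R, V \otimes R)$ or $(S, V \hot S)$, and suppose that $X$ has a differential $d_V \otimes 1 + \theta$, where $\theta$ is $\Sigma$-linear and strictly raises the filtration. Then $X$ is homotopy equivalent over $\Sigma$ to a semi-free module with underlying graded module $H^{\ast}(V) \otimes \Sigma$. In particular, $X$ is homotopically flat, $\sup X \leq \sup V$, and the natural map $X \Lt_{\Sigma} k \lra V$ is a quasi-isomorphism.
\end{lemma}

The case $\Sigma = R$ applies to every $R$-free complex whose reduction is bounded above.

\begin{proof}
Choose a contraction of $V$ onto $H^{\ast}(V)$, extend it $\Sigma$-linearly, and apply the homological perturbation lemma to $\theta$. The series involved converge by completeness. The result is a $\Sigma$-linear homotopy equivalence which reduces to the chosen contraction. Since $H^{\ast}(V)$ vanishes in high degrees, $H^{\ast}(V) \hot S = H^{\ast}(V) \otimes S$. Finally, $\Sigma$ lies in degrees $\leq 0$, so the differential of a generator of $H^{\ast}(V) \otimes \Sigma$ involves only generators of higher degree. Hence this module is semi-free.
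\end{proof}

\begin{lemma}\label{lemnak}
\begin{enumerate}
\item Every complex $L$ of $R$-modules is functorially a finite extension of copies of $L \Lt_R k$. In particular, $\sup L \leq \sup (L \Lt_R k)$, and $L$ is acyclic if $L \Lt_R k$ is.
\item A bounded above dg $S$-module $L$ is acyclic if $L \Lt_S k$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply $L \Lt_R -$ to a composition series of $R$. For (2), suppose that $n = \sup L$ is finite. Then $H^n(L \Lt_S k) = H^n(L) \neq 0$, because $S$ lies in degrees $\leq 0$ and $S^0 = k$.
\end{proof}

\subsection{Compact objects}

\begin{lemma}\label{lemgen}
Let $\Gamma$ be an $R$-free dg $R$-algebra whose reduction is bounded above, and let $N \in D(\Gamma)$. Suppose that $N \Lt_R k$ is compact in $D(\bar{\Gamma})$. Then $N$ is compact, and for all $N' \in D(\Gamma)$ we have
$$\RHom_{\Gamma}(N, N') \Lt_R k \cong \RHom_{\bar{\Gamma}}(N \Lt_R k, N' \Lt_R k).$$
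If $N \Lt_R k$ is a compact generator, then so is $N$.
\end{lemma}

\begin{proof}
By Lemma \ref{lempert}, $\Gamma \Lt_R k \cong \bar{\Gamma}$. By adjunction, the right hand side of the formula equals $\RHom_{\Gamma}(N, N' \Lt_R k)$, and it commutes with direct sums in $N'$. The proof of Lemma \ref{lemnak} (1) expresses $N'$ functorially as a finite extension of copies of $N' \Lt_R k$ in $D(\Gamma)$. So $N$ is compact, and the formula follows.

Suppose that $N \Lt_R k$ is a compact generator and that $\RHom_{\Gamma}(N, N') = 0$. The formula gives $N' \Lt_R k = 0$, whence $N' = 0$. So $N$ is a compact generator.
\end{proof}

\end{document}
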